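\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Exact Large Deviation Function for Low Currents in the Asymmetric Exclusion Process at Any Ratio of Time to Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By writing the total displacement as a minimum over coalescing paths, we find the exact large deviation function for currents below the mean in the asymmetric exclusion process on a ring of $N$ sites, observed in its steady state during a time $t$. The result holds for every density $\rho$, every nonzero asymmetry and every finite limit $\tau$ of $t/N$. It is given by the free energy of a Curie--Weiss magnet, optimized over density profiles of limited slope. For $\tau\to\infty$ we recover the low current tail of Derrida and Lebowitz, with the exponential order of its prefactor, while $\tau=0$ gives the opposite order of limits. For $0<\tau<\infty$ a small deficit $\delta$ of the current has probability $\exp\{-N\delta/[2\rho(1-\rho)]\}$, and the exponent $3/2$ appears only for $\tau^{-2}\ll\delta\ll1$. There is a dynamical phase transition, continuous at half filling and of first order at all other densities.
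\end{abstract}

\maketitle

The asymmetric exclusion process (ASEP) is a basic model both of transport far from equilibrium and of interface growth in the Kardar--Parisi--Zhang (KPZ) class \cite{Lig,HHZ}. Derrida and Lebowitz \cite{DL} used the Bethe ansatz to compute the large deviation function of the total displacement $Y_t$ of the particles, for the totally asymmetric process on a ring of $N$ sites. Their solution requires that $t\to\infty$ before $N\to\infty$, and they asked what happens when the limits are reversed.

Much has been learned since. The long time result has been developed \cite{DA}, extended to partial asymmetry \cite{LK}, and explained at low currents by travelling waves \cite{BD}. For the current through one bond, typical fluctuations are now understood at times $t\sim N^{3/2}$ \cite{relax}, and the probability of a low current is known on the infinite line with step initial data \cite{DZ}. For $t\sim N$ the cost of a density history is described by the Jensen--Varadhan functional \cite{JV}, and Quastel and Tsai \cite{QT} have proved a full large deviation principle for the totally asymmetric process on the line. To obtain the distribution of $Y_t$ from such a principle one would still have to optimize over all histories. The analogous problem for the weak noise KPZ equation has been studied by numerical and asymptotic methods \cite{SSM}.

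Here we determine the probability of any current between zero and its mean, to leading exponential order, when $N$ and $t$ diverge in any ratio. As far as we know, no expression was available for finite $t/N$, even in the totally asymmetric case. Our proof covers every nonzero asymmetry and uses neither the Bethe ansatz nor a hydrodynamic large deviation principle.

We consider $p$ particles on a ring of $N$ sites. Each jumps to an empty neighboring site at rate $1+\gamma$ to the right and $\gamma$ to the left, with $\gamma\ge0$ fixed. The system starts in its steady state, the uniform measure on the $\binom Np$ configurations. We denote by $Y_t$ the number of right jumps minus the number of left jumps up to time $t$, so that $\langle Y_t\rangle=tp(N-p)/(N-1)$. Let
\begin{equation}
J(r)=r(1-r),\qquad S(r)=-r\log r-(1-r)\log(1-r),\qquad U(r)=S(r)-sJ(r).
\end{equation}
We let $N,t\to\infty$ with $p/N\to\rho\in(0,1)$ and $t/N\to\tau\in[0,\infty)$, and we seek, for $s>0$ and $0<j<J(\rho)$,
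\begin{equation}
\Psi(s)=\lim\frac1N\log\langle e^{-sY_t/t}\rangle,\qquad
f(j)=\lim\frac1N\log{\rm Prob}\,(Y_t\le jNt).
\label{def}
\end{equation}

For $\tau>0$ the answer involves density profiles on the unit interval made of three pieces: a plateau of length $\ell_+\ge0$ at density $r_+$, a ramp along which $r'=-(s/\tau)J(r)$, and a plateau of length $\ell_-\ge0$ at density $r_-$, with $0<r_-<r_+<1$. The average of a function $g(r)$ over such a profile is
\begin{equation}
\overline g=\ell_+g(r_+)+\ell_-g(r_-)+\frac\tau s\int_{r_-}^{r_+}\frac{g(r)\,dr}{r(1-r)} .
\end{equation}
Let $C(r)$ be the chord of $U$, that is the affine function equal to $U$ at $r_-$ and $r_+$. We call the profile {\it admissible} if
\begin{equation}
\overline 1=1,\qquad \overline r=\rho,\qquad U\le C\ \text{ on }[r_-,r_+],\qquad \ell_\pm\,[U'(r_\pm)-C']=0 .
\label{adm}
\end{equation}
These conditions include four elementary equations for the five numbers $s,r_\pm,\ell_\pm$.

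We show that the limits (\ref{def}) exist, do not depend on $\gamma$, and are given for $\tau>0$ by
\begin{equation}
\Psi(s)=\max\Big\{U(\rho),\ \max\overline U\Big\}-S(\rho),
\label{psi}
\end{equation}
\begin{equation}
f(j)=\max\Big\{\overline U+sj\ :\ sj=\overline S-C(\rho)\Big\}-S(\rho).
\label{f}
\end{equation}
In (\ref{psi}) the inner maximum is over the admissible profiles with the given $s$, if there are any. In (\ref{f}) it is over the admissible profiles, with any $s$, which satisfy the stated equation. For $\tau=0$, and in particular when $N\to\infty$ before $t\to\infty$,
\begin{equation}
\Psi(s)=U_{\rm c}(\rho)-S(\rho),\qquad f(j)=S\Big(\tfrac12+\sqrt{\tfrac14-j}\,\Big)-S(\rho),
\label{zero}
\end{equation}
where $U_{\rm c}$ is the concave envelope of $U$.

We first analyze the dynamics over a short time interval and use this to write $Y_t$ as a minimum over forests of coalescing paths. We then bound the contribution of every forest, and construct forests which attain the bound. Consequences of (\ref{psi})--(\ref{zero}) are discussed at the end.

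Let $\eta_x$ be the occupation of site $x$, extended periodically. Let $h(x,t)$ be an integer height with $h(x-1,t)-h(x,t)=\eta_x(t)$, which goes up (down) by one when a particle crosses the bond $(x,x+1)$ to the right (left). For real $u$ we set $h(u,t)=h(\lfloor u\rfloor,t)$, so that $Y_t=\int_0^N[h(u,t)-h(u,0)]\,du$. Each $x$ carries two Poisson clocks, of rates $1+\gamma$ and $\gamma$. Their rings replace $h(x)$ by $\min[h(x-1),h(x+1)+1]$ and by $\max[h(x-1)-1,h(x+1)]$ respectively. These rules preserve the order of heights driven by the same clocks.

Cut $[0,t]$ into $M=\lceil t^{3/4}\rceil$ slabs of duration $T=t/M$, and put $L=\lceil T^{1.1}\rceil$. In a given slab we write $h$ for the initial height and $\hat h$ for the final one. The {\it window process} around $x$ uses only the clocks at $|z-x|\le L$, the heights at $x\pm(L+1)$ being frozen. For $|y-x|<T$, let $W(y,x)$ be its final height at $x$ when it starts from the wedge $z\mapsto(y-z)_+$. For $|y-x|\ge T$ we set $W(y,x)=(y-x)_+$. Our first claim is that
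\begin{equation}
\min_{|y-x|\le T+1}[h(y)+W(y,x)]-Z\ \le\ \hat h(x)\ \le\ \min_{|y-x|<T}[h(y)+W(y,x)]+Z ,
\label{env}
\end{equation}
where $Z\ge0$ depends only on $h$ and on the clocks of the window and satisfies, uniformly in $h$,
\begin{equation}
\log\langle e^{kZ}\rangle=o(T)\qquad\text{for every fixed }k>0 .
\label{err}
\end{equation}
An exact formula of this type holds for $\gamma=0$ \cite{Sep}, and an asymptotic one on the KPZ scale for $\gamma>0$ \cite{ACH}. To obtain (\ref{err}) we compare second class particles with a blocking measure, as in \cite{BS}.

The true process and the window process agree at $x$ unless the clocks at $x+L,\dots,x+1$, or those at $x-L,\dots,x-1$, ring in this order during the slab. This event $B$ has probability at most $2[(1+2\gamma)T]^L/L!\le e^{-L}$ for large $T$. It is independent of the number $\nu$ of rings at $x$. The two heights differ by at most $2\nu1_B$, which obeys (\ref{err}). It therefore suffices to treat the window process, and (\ref{env}) will hold whatever the dynamics outside the window. Since $h$ lies below each wedge $g_y(z)=h(y)+(y-z)_+$, the upper bound follows from the preservation of order.

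For the lower bound, take two heights $g$ and $\tilde g$ in the window such that every particle of $g$ is also a particle of $\tilde g$. Let $D$ be the amount, at $x$, by which the minimum of their evolutions exceeds the evolution of $\min(g,\tilde g)$. If $g$ and $\tilde g$ do not cross, $D=0$. Otherwise, read from left to right the sites occupied in $\tilde g$ but not in $g$. Write $1$ if the site is occupied in the process started from $\min(g,\tilde g)$, and $0$ if it is not. This word is initially $0\cdots01\cdots1$. At the end of the slab, $D$ is the smaller of the number of $1$'s at sites $\le x$ and the number of $0$'s at sites $>x$. Hence $D^2\le i$, where $i$ counts the pairs in which a $1$ precedes a $0$.

A ring which changes $(g,\tilde g)$ leaves the word unchanged. The word changes only when two letters on adjacent sites are exchanged, at rate $1+\gamma$ for $10\to01$ and $\gamma$ for $01\to10$. These exchanges satisfy detailed balance for the weight $q^i$, with $q=\gamma/(1+\gamma)$. Thus the law of $(g,\tilde g)$ multiplied by $q^i$ solves the joint master equation. It dominates the true joint law initially, so each word has probability at most $q^i$ at all times. The number of words with a given $i$ is at most the number of partitions of $i$, which is $e^{O(\sqrt i)}$. Summing over $i$ gives $\log\langle e^{kD}\rangle\le{\rm const}\,(1+k^2)$ for all $k>0$.

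Now choose $n=O(T^{0.2})$ sites $y_1<\dots<y_n$ in the window, including both ends, with spacings at most $T^{0.9}$. Then $h\ge\min_lg_{y_l}-T^{0.9}$. Every particle of $\min(g_{y_1},\dots,g_{y_l})$ is a particle of $g_{y_{l+1}}$, so the last estimate can be applied $n-1$ times:
$$
\hat h(x)\ge\min_l\hat g_{y_l}(x)-T^{0.9}-\sum_{l<n}D_l .
$$
By H\"older's inequality, $\log\langle e^{k\sum D_l}\rangle=O(n^2)=o(T)$. Finally, a wedge is the lowest height with its end values, so $\hat g_y(x)\ge h(y)+(y-x)_+$. The right side does not decrease as $y$ moves away from $x$. Any $y_l$ with $|y_l-x|\ge T$ may therefore be replaced by $x\pm\lceil T\rceil$. This proves (\ref{env}) and (\ref{err}).

We next need the exponential moments of $W$. Let $\phi(w)=\log(1+e^w)$. If $r=\phi'(w)$, then $J(r)=\phi''(w)$ and $S(r)=\phi(w)-wr$. For $m>0$ and real $\theta$, put $r_1=\phi'(\theta)$, $r_2=\phi'(\theta-m)$, $\kappa=\phi(\theta)-\phi(\theta-m)$ and
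$$
A(\theta,v)=\int_{\theta-m}^{\theta}[\phi''(w)-v\phi'(w)]\,dw=r_1-r_2-\kappa v .
$$
With $v=(x-y)/T$, we claim that
\begin{align}
\log\langle e^{-mW(y,x)}\rangle&\le-TA(\theta,v)+o(T),\label{Wup}\\
\log\langle e^{-mW(y,x)}\rangle&\ge-TA(\theta,v)-2mT\,|v-(1-r_1-r_2)|-o(T)\qquad(|v|<1).\label{Wlow}
\end{align}
Both are uniform for bounded $\theta$ and $m$, with $m$ bounded away from zero in (\ref{Wlow}). For $v=0$ they give the exponents of Das and Zhu \cite{DZ}. We derive them from an identity of the type of Rains and of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}, inverted in the manner of \cite{GS}.

Take $x=0$ and $h(0)=0$, and connect the sites $-L,\dots,L+1$ to two reservoirs. The first site is filled at rate $(1+\gamma)r_1$ and emptied at rate $\gamma(1-r_1)$. The last is filled at rate $\gamma r_2$ and emptied at rate $(1+\gamma)(1-r_2)$. Start from the product measure $\pi$ with density $r_1$ at $z\le0$ and $r_2$ at $z\ge1$. Give a weight $e^{-m}$ to each right jump across $(0,1)$ and $e^m$ to each left jump.

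In the weighted master equation applied to $\pi$, each bond $(z,z+1)$ contributes $(\eta_{z+1}-\eta_z)\pi$. This includes the bond $(0,1)$, because $r_1(1-r_2)=e^mr_2(1-r_1)$. The reservoirs contribute $(\eta_{-L}-r_1)\pi$ and $(r_2-\eta_{L+1})\pi$. The sum telescopes, which gives the first of the identities
$$
\langle e^{-m\hat h(0)}\rangle=e^{-T(r_1-r_2)},\qquad\langle e^{-mh(y)}\rangle=e^{\kappa y}.
$$
The second is a direct computation, for either sign of $y$.

We insert these in (\ref{env}). All the variables there have exponential moments $e^{O(T)}$, so by (\ref{err}) and H\"older's inequality $Z$ changes the averages only by factors $e^{o(T)}$. As $W$ is independent of $h$, the upper bound in (\ref{env}) gives (\ref{Wup}) for $|v|<1$. For $|v|\ge1$, (\ref{Wup}) follows from $J(r)\le\min(r,1-r)$.

The lower bound in (\ref{env}) shows that (\ref{Wup}) is an equality for at least one $y$. The corresponding $v$ must tend to $1-r_1-r_2$. Indeed $\partial_\theta A=(r_1-r_2)(1-r_1-r_2-v)$, so otherwise (\ref{Wup}) would fail for a nearby $\theta$. Now (\ref{Wlow}) follows, because $\kappa\le m$ and because, by the preservation of order, $W$ changes by at most one when $y$ moves by one site within $|y-x|<T$.

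We now iterate (\ref{env}). Fix a small $\epsilon>0$, cut $[0,N)$ into blocks of lengths between $\epsilon t/2$ and $\epsilon t$, mark one site in each block, and extend periodically. From each marked site a walker goes backward in time, from $t$ to $0$. A {\it forest} $F$ gives each walker, in each slab, an upper site $x$ and a lower site $y$ with $|x-y|\le T+1$, subject to three rules.

(i) The paths are periodic and keep their order.

(ii) Walkers with the same upper site form a cluster, which stays together down to time $0$. The upper sites of different clusters are more than $2L$ apart.

(iii) The shifts of a walker, from its marked site to its first upper site and from each lower site to the next upper site, add up to at most $L^2=o(t)$ in absolute value.

There are $O(N/\epsilon T)$ pairs of a walker and a slab in one period, so the number of forests is $e^{o(N)}$. We call a cluster in a slab an {\it edge} $e$. We write $W_e$ for its $W(y,x)$, and $b_e$ for the total length of its blocks. No walker travels more than $t+o(t)$, so $b_e\le3t$. Let $y(u)$ be the position at time $0$ of the walker whose block contains $u$, and define
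\begin{equation}
Y_F=\int_0^N[h(y(u),0)-h(u,0)]\,du+\sum_eb_eW_e ,
\label{YF}
\end{equation}
the sum being over one period. By (ii), the $W_e$ are independent of one another and of the initial state. We claim that, outside an event whose probability is $o(e^{-kN})$ for every $k$,
\begin{equation}
Y_t\ge\min_FY_F-O(\epsilon Nt),\qquad Y_t\le Y_F+O(\epsilon Nt)\ \text{ if all edges of $F$ have }|x-y|<T .
\label{forest}
\end{equation}
Here and below the constants in $O(\epsilon)$ do not depend on $\epsilon$, and $t$ is large enough for the given $\epsilon$.

The second inequality is obtained by adding the upper bounds (\ref{env}) along the paths and using $|h(x+1)-h(x)|\le1$. For the first we build a forest slab by slab. At the top of a slab we group the clusters linked by gaps of at most $2L$, and move each group to its leftmost site. There are too few walkers for a group to encircle the ring. Each cluster then steps to a site $y$ which minimizes the left side of (\ref{env}). A walker whose final cluster has $n$ members is shifted by at most $2Ln$ in all. Hence $(n-2)\epsilon t/2\le2(t+M)+2Ln$, so that $n=O(1/\epsilon)$ and (iii) holds.

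In both inequalities there remains the error $Z_F=\sum_eb_eZ_e$. Conditioning on successive slabs, (\ref{err}) and (ii) give $\langle e^{kZ_F/t}\rangle=e^{o(N)}$ for every $k$, uniformly in $F$. Chebyshev's inequality and a sum over the $e^{o(N)}$ forests show that $\max_FZ_F\le\epsilon Nt$ outside an event of the stated size. This proves (\ref{forest}). By the Cauchy--Schwarz inequality, that event is also negligible in the averages of $e^{-sY_t/t}$ and $e^{-sY_F/t}$, whose second moments are $e^{O(N)}$.

To estimate the generating function of $Y_F$, we attach to each point $u$ the numbers
$$
w(u)=c+s\,\frac{y(u)-u}t,\qquad r(u)=\phi'(w(u)),
$$
with $c$ fixed by $\int_0^Nr\,du=N\rho$. Since $|y(u)-u|\le2t$, the function $w$ is bounded when $s$ is bounded. The points of an edge $e$ have a common $y(u)$, so on them $w$ sweeps an interval of length $m=sb_e/t$. We use this interval as $[\theta-m,\theta]$ in (\ref{Wup}). The displacements $x-y$ along the path of $u$ add up to $u-y(u)+O(\epsilon t)$. Therefore
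\begin{equation}
\sum_e\log\langle e^{-sb_eW_e/t}\rangle\le-\int_0^N[sJ(r)+(w-c)r]\,du+O(\epsilon N).
\label{edges}
\end{equation}

For the first term of (\ref{YF}), let $u^*(z)=\inf\{u:y(u)\ge z\}$ and $w^*(z)=c+s[z-u^*(z)]/t$. Writing height differences as sums of occupations and using periodicity, we have
$$
-\frac st\int_0^N[h(y(u),0)-h(u,0)]\,du=\sum_{z=1}^N\eta_z(0)\,[w^*(z)-c].
$$
The steady state average of the exponential of this sum is $\binom Np^{-1}e^{-cp}P\prod_z(1+e^{w^*(z)})$. Here $P$ is the probability that independent Bernoulli variables with means $\phi'(w^*(z))$ add up to $p$.

Complete the graph $z=y(u)$ to a staircase. For any smooth $g$, the form $g(c+s(z-u)/t)\,(dz-du)$ integrates to zero over one period of this staircase. Hence $\sum_zg(w^*(z))=\int_0^Ng(w)\,du+o(N)$. Taking $g=\phi'$ shows that the Bernoulli means add up to $p+o(N)$. They are bounded away from $0$ and $1$, so $P=e^{o(N)}$. Taking $g=\phi$ then shows that the logarithm of the average equals
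\begin{equation}
\int_0^N[\phi(w)-cr]\,du-NS(\rho)+o(N).
\label{init}
\end{equation}
Adding (\ref{edges}) and (\ref{init}), we find for every forest
\begin{equation}
\log\langle e^{-sY_F/t}\rangle\le\int_0^NU(r(u))\,du-NS(\rho)+O(\epsilon N).
\label{key}
\end{equation}

Suppose now that $\tau>0$. We may take $t=\tau N$, since changing $t$ by $o(N)$ changes $Y_t$ by at most a Poisson variable of mean $o(Nt)$. The periodic function $[y(u)-u]/t$ has slope $-1/t$ and jumps only upward, so it descends through every level between its extremes. Its decreasing rearrangement, as a function of $\zeta=u/N$, therefore belongs up to a constant to
$$
X=\{\xi\text{ Lipschitz on }[0,1]:\ \xi(0)=0,\ -1/\tau\le\xi'\le0\}.
$$
This set is convex, and compact in the uniform norm. The right side of (\ref{key}) is $N[K(\xi,s)+O(\epsilon)]$, where
\begin{equation}
K(\xi,s)=\int_0^1U(r)\,d\zeta-S(\rho),\qquad r=\phi'(c+s\xi),\qquad\int_0^1r\,d\zeta=\rho .
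\end{equation}

The function $K$ is smooth. We call $\xi$ {\it stationary} if no variation within $X$ increases $K$ to first order. Let us show that for $s>0$ a stationary $\xi$ gives either the uniform profile $r=\rho$ or an admissible one. Put
$$
\Lambda(\zeta)=\int_0^\zeta[U'(r)-\sigma]J(r)\,d\zeta',
$$
with $\sigma$ chosen so that $\Lambda(1)=0$. Taking into account the change of $c$, a variation $d\xi$ gives $dK=-s\int_0^1\Lambda\,(d\xi)'\,d\zeta$. Stationarity thus requires, almost everywhere, $\xi'=-1/\tau$ where $\Lambda>0$ and $\xi'=0$ where $\Lambda<0$. On a maximal interval where $\Lambda<0$, the density would be constant and $\Lambda$ would be affine and zero at both ends, which is impossible. So $\Lambda\ge0$.

It follows that $[U'(r)-\sigma]r'=-(s/\tau)\Lambda'$ almost everywhere, both sides vanishing almost everywhere on the set $\Lambda=0$. For a nonuniform profile, with $r_+=r(0)$ and $r_-=r(1)$, integration gives $\sigma=C'$ and
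\begin{equation}
C(r(\zeta))-U(r(\zeta))=\frac s\tau\,\Lambda(\zeta)\ge0 .
\label{chord}
\end{equation}
The function $U''=2s-1/J$ is strictly concave. Hence $U-C$ cannot have a maximum between two minima, and $U<C$ strictly between $r_-$ and $r_+$. There $\Lambda>0$, so the profile is a ramp. On a plateau $\Lambda=0$, so $U'=\sigma$. These are the conditions (\ref{adm}).

Conversely, every admissible profile defines a $\xi\in X$ which obeys (\ref{chord}) with $\sigma=C'$. For such a profile an integration by parts gives
\begin{equation}
-\partial_sK=\overline J-\frac1\tau\int_0^1\Lambda\,d\zeta=\frac{\overline S-C(\rho)}s .
\label{cur}
\end{equation}
We call this number the current of the profile. On a plateau $U''\le0$, that is $J\le1/2s$, and the ramp contributes at most $\tau/s$ to $\overline J$. Thus
\begin{equation}
-\partial_sK\le\overline J\le(\tau+\tfrac12)/s .
\label{bound}
\end{equation}
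A maximizer of $K(\cdot,s)$ is stationary, so (\ref{forest}) and (\ref{key}) give the upper bound in (\ref{psi}).

As we shall see, $\Psi$ can have a corner, so the usual Legendre transform argument does not determine $f$. We use instead a mountain pass argument \cite{AR}. Fix $j$, choose $s_1$ with $s_1\min[j,J(\rho)-j]>\tau+2$, and put $G=K+sj$ on $X\times[0,s_1]$. Let $f^*(j)$ be the supremum, over continuous paths from the face $s=0$ to the face $s=s_1$, of the minimum of $G$ along the path. For fixed $s_1$ it is continuous in $j$. Paths with constant $\xi$ are allowed, so for each $\xi$ there is an $s$ with $G(\xi,s)\le f^*(j)$. We apply Chebyshev's inequality to each forest with its own $s$. By (\ref{forest}) and (\ref{key}),
\begin{equation}
\limsup\frac1N\log{\rm Prob}\,(Y_t\le jNt)\le f^*(j).
\label{upper}
\end{equation}

At $s=2$ the function $U$ is concave, so $f^*\le-2[J(\rho)-j]<0$. The path $\xi=-\zeta/\tau$ gives $f^*\ge-\tau-\log2$. On the face $s=0$ we have $G=0$. On the face $s=s_1$, the uniform profile has $G<-\tau-2$, and admissible profiles have $G>0$ by (\ref{bound}). So the compact level set $G=f^*$ avoids the first face and contains no stationary $\xi$ on the second.

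This level set must contain a point with $0<s<s_1$, $\xi$ stationary and $\partial_sG=0$. Otherwise, near each of its points, $G$ could be increased to first order, either by moving $\xi$ toward a fixed element of $X$ or, away from the faces, by changing $s$. A partition of unity combines these motions into a continuous vector field. The derivative of $G$ along it is nonnegative everywhere, and bounded below by a positive constant near the level set. A small fixed step along this field stays in $X\times[0,s_1]$ and preserves both faces. It turns a path whose minimum is close enough to $f^*$ into one whose minimum exceeds $f^*$, a contradiction.

The point just found is not the uniform profile, for which $\partial_sG=j-J(\rho)\ne0$. Therefore $f^*(j)=\overline U+sj-S(\rho)$ for some admissible profile of current $j$.

It remains to show that every admissible profile is realized by a forest. We use sticky particles, which play a similar role for the moments of the stochastic heat equation \cite{Tsai}. Stretch the profile over $0\le u<N$, write it as $r(u)=\phi'(w(u))$, and choose blocks which do not straddle the ends of the ramp. Give each walker the mass $\int J(r)\,du$ of its block. With the same weight $J(r)\,du$, let its starting point be the mean of $u$ over the block, and its velocity (per unit of forward time) the mean of $1-2r$. The walkers move backward in time and stick together when they meet, conserving mass and momentum. On the ramp $J(r)\,du$ is proportional to $dr$. A cluster covering the densities from $r_2$ to $r_1$ therefore has velocity $1-r_1-r_2$, as required in (\ref{Wlow}).

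Since $U'(r)=-w-s(1-2r)$, free motion would bring the point $u$ at time $0$ to
$$
u-t(1-2r)=y_0(u)+\frac ts\,[U'(r)-\sigma],\qquad y_0(u)=u+\frac ts\,[w(u)+\sigma].
$$
On a plateau the last term vanishes, and on the ramp $y_0$ is constant. Consider first the walkers of the ramp alone. Each cluster is at the center of mass of the free positions of its members. Because $\Lambda\ge0$, with equality at both ends of the ramp, the leftmost cluster ends at a point $\ge y_0$ and the rightmost at a point $\le y_0$. So they all end at $y_0$.

The velocities are ordered within a period, so the gaps inside a period do not increase as time goes backward. At time $0$ the walkers of the plateaus are still at least $\epsilon t/4$ from their neighbors in that period. The gap between two periods does not decrease. Hence there are no other collisions, and $y(u)=y_0(u)+O(\epsilon t)$ for all $u$.

To obtain a forest we round the positions to the lattice at the ends of the slabs, and merge clusters there once they are within $3L$. Neighbors on the ramp approach each other at a speed bounded below for fixed $\epsilon$. Each of the boundedly many collisions is thus advanced by a time $O(L)$ at fixed $\epsilon$, and (i)--(iii) hold. All speeds are bounded away from $1$. The function $w$ attached to this forest differs from that of the profile by $O(\epsilon)$. The velocity mismatch in (\ref{Wlow}) is therefore $O(\epsilon)$, except in a vanishing fraction of the slabs. Since $\sum_eTsb_e/t=sN$, both (\ref{edges}) and (\ref{key}) become equalities:
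\begin{equation}
\log\langle e^{-sY_F/t}\rangle=N[K(\xi,s)+O(\epsilon)].
\label{sharp}
\end{equation}
With (\ref{forest}), this gives the lower bound $\overline U-S(\rho)$ for $\Psi$. Jensen's inequality gives the lower bound $-sJ(\rho)=U(\rho)-S(\rho)$. This proves (\ref{psi}).

For the same forest and any $s'$ near $s$, (\ref{key}) reads $\log\langle e^{-s'Y_F/t}\rangle\le N[K(\xi,s')+O(\epsilon)]$. Let $j=-\partial_sK$ be the current of the profile, and weight the histories by $e^{-sY_F/t}$. By (\ref{sharp}) and Chebyshev's inequality, $Y_F/Nt$ then lies within any given distance of $j$ with probability tending to one, if $\epsilon$ is small enough. Removing the weight and using (\ref{forest}), we get for every $j'>j$
$$
\liminf\frac1N\log{\rm Prob}\,(Y_t\le j'Nt)\ge\overline U+sj-S(\rho).
$$
Apply this to the profiles given by the mountain pass, and let $j$ increase to $j'$. With (\ref{upper}) and the continuity of $f^*$, this shows that $f$ exists and equals $f^*$. Apply it next to any admissible profile of current $j$, and let $j'$ decrease to $j$. This shows that no such profile gives more than $f(j)$, and proves (\ref{f}).

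For $\tau=0$, (\ref{forest}) and (\ref{key}) give the upper bound $U_{\rm c}(\rho)-S(\rho)$ for $\Psi$. If $U_{\rm c}(\rho)=U(\rho)$, Jensen's inequality gives the matching lower bound. Otherwise $s>2$, and $\rho$ lies strictly between the two maxima $(1\pm\mu)/2$ of $U$, where $\mu$ is the largest solution of
\begin{equation}
\mu=\tanh(s\mu/2).
\label{CW}
\end{equation}
When $t/N$ is small there is an admissible profile, with $t/N$ in place of $\tau$, which has plateaus at these two densities. Its ramp contains a bounded number of blocks, so the construction above applies with the same error bounds, and $\overline U\to U_{\rm c}(\rho)$. This gives $\Psi$ in (\ref{zero}). In this range of $s$, $\Psi$ is differentiable and $-\Psi'=(1-\mu^2)/4$ takes every value between $0$ and $J(\rho)$. The Legendre transform then gives $f$ in (\ref{zero}), and the proof is complete.

We turn to some consequences. The long time result is recovered by keeping $a=s/\tau$ fixed. For every $\xi\in X$, the function $c+s\xi$ stays within $a$ of $\log[\rho/(1-\rho)]$. Once $\tau$ exceeds a finite value, $U''=2a\tau-1/J$ is positive on the corresponding range of densities. Plateaus are then excluded and the uniform profile is not optimal. The conditions (\ref{adm}) give $r_+=(1-e^{-a\rho})/(1-e^{-a})$ and $r_-=e^{-a(1-\rho)}r_+$, and (\ref{psi}) becomes
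\begin{equation}
\log\langle e^{-aY_t/N}\rangle=-t\,\frac{(1-e^{-a\rho})(1-e^{-a(1-\rho)})}{1-e^{-a}}
-N\left[S(\rho)-\frac1a\int_{r_-}^{r_+}\frac{S(r)\,dr}{r(1-r)}\right]+o(N).
\label{long}
\end{equation}

By the preservation of order, the values of $Y_t$ for two initial configurations driven by the same clocks differ by at most $2N^2$. The left side of (\ref{long}) is therefore within $2aN$ of $t\lambda(-a/N)$, where $\lambda(\alpha)=\lim_{t\to\infty}t^{-1}\log\langle e^{\alpha Y_t}\rangle$ is the eigenvalue studied in \cite{DL}. Letting $\tau\to\infty$, we see that the coefficient of $t$ in (\ref{long}) is the limit of $\lambda(-a/N)$, for every $\gamma$. It agrees with the Bethe ansatz result for $\gamma=0$ \cite{DA,BD}. The second term is the exponential order of the amplitude of $e^{\lambda t}$, which the eigenvalue does not determine.

At half filling the optimization can be done for all $s$ and $\tau>0$. For $s\le2$ there is no admissible profile. For $s>2$, suppose that $r_++r_->1$. The condition $\overline r=1/2$ then forces $\ell_->0$, and $U(r_-)=U(1-r_-)<C(1-r_-)$ forces $C'>0$. So $U'(r_-)>0$ and $r_-<(1-\mu)/2$. But the tangent at such a point never meets $U$ again, a contradiction. The case $r_++r_-<1$ is symmetric. Thus $r_++r_-=1$, the chord is horizontal, and $r_+\le(1+\mu)/2$, with equality if there are plateaus. This leaves a single profile, and it has $\overline U>U(1/2)$. Hence
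\begin{equation}
\Psi(s)=\int_0^1U\Big(\phi'\big(s\min[\mu,\zeta/2\tau]\big)\Big)\,d\zeta-\log2,\qquad f(j)=\min_{s>0}\,[\Psi(s)+sj].
\end{equation}
There is a continuous transition at $s=2$, where $\mu$ becomes positive. If $\tau>1/2$, the plateaus disappear at $\mu=1/2\tau$, and beyond this point (\ref{long}) holds. If $\tau\le1/2$, the long time form is never reached.

For $\rho\ne1/2$ and $\tau>0$ the transition is of first order. To see this, let $\delta=J(\rho)-j$ be the current deficit of an admissible profile, and $V=\overline{(r-\rho)^2}$. From (\ref{cur}) and $S''\le-4$,
\begin{equation}
s\delta=S(\rho)-\overline S+C(\rho)-U(\rho)\ge2V .
\label{deficit}
\end{equation}
At $s_0=1/[2J(\rho)]$ we have $U''(\rho)=0$ and $U'''(\rho)\ne0$. Take a trial profile with one plateau and a ramp of small height $d$ on the side of $1/2$. It gains order $d^4$ from the cubic term of $U$, while the higher terms contribute $O(d^5)$. So the uniform profile stops being optimal at some $s_c<s_0$. For $s>s_c$, the interval $[r_-,r_+]$ of a maximizer contains both $\rho$ and a point where $U''\ge0$. Its length therefore stays bounded below as $s$ decreases to $s_c$. The limit is a nonuniform maximizer at $s_c$, with $\delta>0$ by (\ref{deficit}), and $\Psi'$ jumps there.

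The behavior close to the mean current also follows from (\ref{deficit}). Let $\delta\to0$ at fixed $\tau>0$. By (\ref{bound}) $s$ stays bounded, so $V\to0$ and $r_\pm\to\rho$. The profile must then have a plateau, so $U''$ vanishes somewhere in $[r_-,r_+]$. Hence $s\to s_0$ and $\overline U-U(\rho)=o(V)=o(\delta)$. Since $f=\overline U-U(\rho)-s\delta$,
\begin{equation}
f\simeq-\frac{\delta}{2\rho(1-\rho)}\qquad\text{for }\delta\to0 .
\label{linear}
\end{equation}
The tail is exponential, with a slope which does not depend on $\tau$.

To see how the exponent $3/2$ of \cite{DL} emerges, let $\tau\to\infty$ at fixed $\beta=s/s_0>1$. The maximizer is a pure ramp with $V\simeq s^2J(\rho)^2/12\tau^2$, the function $\Psi$ is smooth, and $\overline U-U(\rho)\simeq U''(\rho)V/2$. This gives the crossover in parametric form,
\begin{equation}
\tau^2\delta\to\frac{\beta(3\beta-2)}{48},\qquad\tau^2f\to-\frac{\beta^2(2\beta-1)}{96\,\rho(1-\rho)} .
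\label{cross}
\end{equation}
As $\beta\to1$ the ratio $f/\delta$ takes the value (\ref{linear}). For large $\beta$ one finds $Nf\simeq-4t\delta^{3/2}/[3\rho(1-\rho)]$. (This constant is also the one implied by the coefficient of $t$ in (\ref{long}). The constant printed in the arXiv version of \cite{DL} is larger by a factor $\sqrt2$.) The long time tail is thus seen at a small deficit $\delta$ only when $t\gg N/\sqrt\delta$.

Equation (\ref{CW}) is the equation of state of a Curie--Weiss magnet, with $s/2$ as inverse temperature. The reason is simple for $t\ll N$. A density fluctuation much wider than $t$ survives the whole observation, and it trades the entropy $S$ against the current $J$. The less obvious fact is that for $t\sim N$ the whole effect of the dynamics on $\Psi$ is the bound $r'\ge-(s/\tau)J(r)$ on the slope of the profile.

Unlike the eigenvalue of \cite{DL}, our formulas are asymptotic in $N$. They also do not cover currents above the mean, whose cost in \cite{DL} is larger by a factor $N$. The representation (\ref{forest}) holds for any initial state, since the steady state entered only through (\ref{init}) and the mean of $Y_t$. It would be interesting to solve the resulting optimization for a flat initial state, and to see whether a similar constraint on the slope governs open systems or systems with several species.

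\end{document}
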